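\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.6cm]{geometry}
\setlist[itemize]{leftmargin=*}
\setlist[enumerate]{leftmargin=*,label=(\arabic*)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\qc}{q_{\mathrm c}}
\newcommand{\qct}{\tilde q_{\mathrm c}}
\newcommand{\code}{\operatorname{code}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\In}{\operatorname{In}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Probabilistic cellular automata and bootstrap percolation without sharpness}
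\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hartarsky proved that the phase transition is sharp for attractive probabilistic cellular automata with an absorbing state, and for bootstrap percolation with update family in a half-space. We show that neither hypothesis can be dropped. There is a nonempty open set of one-dimensional attractive automata which are all ergodic, but none exponentially so. There is also a two-dimensional update family for which, on an interval of densities, every site becomes infected but the infection time has a heavy tail. This disproves the sharpness conjecture for bootstrap percolation and gives a kinetically constrained model which is ergodic and gapless on an interval of parameters. Both examples come from one monotone self-simulating construction.
\end{abstract}

\section{Introduction}
Monotone models with short-range interactions are expected to have sharp phase transitions: away from critical points, ergodicity should come with an exponential rate. Using the method of Duminil-Copin, Raoufi and Tassion \cite{DRT}, Hartarsky \cite{H22} confirmed this for attractive probabilistic cellular automata (PCA) with an absorbing state. He deduced the same for bootstrap percolation (BP) and kinetically constrained models (KCM) whose update family lies in a half-space.

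He asked for an analogue of the first result without the absorbing state \cite[Section 4]{H22}, and conjectured the second for all update families \cite[Conjecture 8.1]{H21}. We prove that both extensions are false.

\subsection{Models}
\paragraph{Attractive PCA} We use the setting of \cite{H22}, which allows memory, in dimension one. Space-time is $\bbZ^2$, with time as the second coordinate. Fix a range $r$ and let $\Lambda=([-r,r]\times[-r,-1])\cap\bbZ^2$. An \emph{up-family} is a family of subsets of $\Lambda$ closed under taking supersets, and an \emph{attractive PCA} is a probability measure $\upsilon$ on up-families. These measures form a finite-dimensional simplex. Given i.i.d.\ up-families $(\cU_z)_{z\in\bbZ^2}$ with law $\upsilon$, the set $\sigma$ of sites in state $1$ evolves by
\[z\in\sigma\iff(\sigma-z)\cap\Lambda\in\cU_z.\]
The PCA is \emph{absorbing} if $\upsilon(\{2^\Lambda\})=0$. Let $\eta^{\mathbf 1}$ and $\eta^{\mathbf 0}$ be the processes started from all ones and all zeros, and set
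\[m_t=\bbP_\upsilon\left(\eta_0^{\mathbf 1}(t)\neq\eta_0^{\mathbf 0}(t)\right)=\bbP_\upsilon\left(\eta_0^{\mathbf 1}(t)=1\right)-\bbP_\upsilon\left(\eta_0^{\mathbf 0}(t)=1\right).\]
This is nonincreasing in $t$. The PCA is \emph{ergodic} if $m_t\to0$, which amounts to uniqueness of the invariant measure, and \emph{exponentially ergodic} if $m_t$ decays exponentially.

\paragraph{Bootstrap percolation and KCM} An \emph{update family} $\cX$ is a finite family of finite subsets of $\bbZ^2\setminus\{0\}$. Initially each site is infected independently with probability $q$, and healthy otherwise. At each step a healthy site $z$ becomes infected if $z+X$ is entirely infected for some $X\in\cX$. Infected sites never recover. Let $\tau_0$ be the infection time of the origin and $\qc=\inf\{q:\bbP_q(\tau_0<\infty)=1\}$. In the associated KCM each site is resampled at rate one from its Bernoulli law, provided that $z+X$ is entirely infected for some $X\in\cX$.

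\subsection{The phase diagram of PCA}
The main result of \cite{H22} contains the following statement, in every dimension.
\begin{thm}[{\cite[Theorem 1.2]{H22}}]
\label{th:H}
In the space of absorbing attractive PCA, every interior point of the set of ergodic PCA is exponentially ergodic, and every ergodic PCA is a limit of such points.
\end{thm}
B\'erard, Dembin and Mar\^ech\'e \cite{BDM} proved the continuous-time version. They also asked whether every monotone ergodic automaton, absorbing or not, has arbitrarily small exponentially ergodic perturbations. For other positive results under structural assumptions, see \cite{CS,MT}. Our first main result is that without absorption exponential ergodicity is not even dense in the ergodic phase.
\begin{thm}
\label{th:PCA}
For some range $r$ there is a nonempty open set of one-dimensional attractive PCA, each of which is ergodic and satisfies $m_t\ge t^{-11}$ for all large $t$.
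\end{thm}
The set is a neighbourhood of a monotone deterministic automaton whose output is replaced by a fair coin with probability $1/2$.

\subsection{Bootstrap percolation and kinetically constrained models}
\begin{thm}
\label{th:BP}
There exist an update family on $\bbZ^2$ and $\varepsilon>0$ such that for every $q\in[1/4-\varepsilon,1/4+\varepsilon]$ we have $\bbP_q(\tau_0<\infty)=1$ and $\bbP_q(\tau_0>t)\ge t^{-14}$ for all large $t$.
\end{thm}
Placing the family in a coordinate plane gives the same in every dimension $d\ge2$.

By \cite[Theorems 3.5 and 3.7]{H21}, each update family has a second threshold $\qct\ge\qc$ with the following properties. For $q>\qct$, the probability that the initial infections in $[-t,t]^2$ fail to infect the origin decays exponentially in $t$. For $q<\qct$, the mean of $\tau_0$ is infinite and the KCM has zero spectral gap. Conjecture 8.1 of \cite{H21} states that $\qc=\qct$. For $q>\qct$ the tail of $\tau_0$ decays faster than any power, and the KCM is ergodic for $q>\qc$ by \cite{CMRT}. Theorem~\ref{th:BP} therefore has the following consequence.
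\begin{cor}
There is an update family on $\bbZ^2$ with $\qc<\qct$. For all $q\in(\qc,\qct)$ its KCM is ergodic and has zero spectral gap.
\end{cor}

\subsection{The construction}
Rare patterns in the noise, called seeds, launch long thin space-time structures, called bodies. A body reads the signals crossing it, evaluates a monotone circuit and sends the result out as new signals. Together the bodies of one level simulate the longer and sparser bodies of the next level, and so on forever. Bodies of all lengths occur, and this creates long-range dependence. On the other hand, most bodies have nothing to simulate and send no signals. Since they are thin and parallel, they do not percolate, and this gives ergodicity.

Self-simulation in the presence of noise is due to G\'acs \cite{G86,G01}, following ideas of Kurdyumov. We use the recursion theorem with growing scales as Durand, Romashchenko and Shen \cite{DRS} do, and we make circuits monotone by the classical two-wire coding of bits \cite{Gol}. Embedded computation has produced unusual phase diagrams for non-monotone automata \cite{STT,MST}. The difficulty specific to the monotone case is that a region filled with ones contains all possible structures at once. We therefore build no regular lattice of simulated cells. Bodies sit at random positions, and every structure carries a unary clock which eventually runs out.

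\subsection{Organisation}
Section~\ref{sec:env} defines a hierarchy of random sets and estimates their densities. Section~\ref{sec:sim} builds the self-simulation on top of them. In Section~\ref{sec:base} we implement the first level with two states and prove Theorems~\ref{th:PCA} and~\ref{th:BP}.

\section{The random environment}
\label{sec:env}
\subsection{Scales}
Distances and balls refer to the supremum norm. Fix $n=1000$ and $N=50n$, and let $\ell$ be a large integer. Unless otherwise stated, constants depend neither on $\ell$ nor on the level $j$, and inequalities hold for all $j$ once $\ell$ is large enough. For $j\ge0$ put $\ell_j=\ell2^{j/n}$ and
\begin{gather*}
R_j=2^{\lceil\ell_j\rceil},\qquad k_j=2^{\lceil\ell_j/n^2\rceil},\qquad \lambda_j=2^{-(2-3/n^2)\ell_j},\qquad \mu_j=R_j/k_j^{12},\\
T_j=64R_{j+1}/R_j,\qquad W_j=T_j/k_{j+1}^{10},\qquad H_j=(48R_j,-2R_j)+[0,R_j)^2,\\
u_j=R_j(1+2^{-j},1),\qquad v_j=R_j(-1-2^{-j},1).
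\end{gather*}
\textbf{Convention.} We drop the index $j$, and a hat denotes the same object at level $j+1$.

One checks that $u,v\in\mu\bbZ^2$ and
\begin{equation}
\label{eq:scales}
\lambda_j=\Theta(k^3/R^2),\quad\lambda_{j+n}=\lambda_j^2,\quad \hat k\le k^{1.01},\quad k^{600}\le W\le T\le k^{700},\quad 1\le\hat T/T\le k.
\end{equation}
Any fixed polynomial in $\ell_j$, and hence any fixed exponential in $j$, is at most $k^{0.01}$.

Write $z=\xi(z)u+\zeta(z)v$, and call $\xi(z)$ the \emph{column} and $\zeta(z)$ the \emph{row} of $z$. Both are at most $|z|/R$ in absolute value. Two distinct points $y,z$ with $|y-z|\le10^3\hat R$ \emph{share a column} if $|\xi(y-z)|\le100W$, and \emph{share a row} if $|\zeta(y-z)|\le100W$. A \emph{$j$-path} is a sequence of points with steps of length at most $10^5R$.

\subsection{Seeds, nodes and defects}
The environment at level $j$ consists of the following subsets of $\bbZ^2$: the \emph{defects} $D$, the \emph{debris} $B$, and, for each $J\in I_j=\{j+1,\dots,N+nj\}$, the sure and possible \emph{seeds of type $J$}, denoted by $Y_J^-\subset Y_J^+$. For $j\ge1$ there are also sure and possible \emph{nodes} $X^-\subset X^+$. Level $0$ has no debris and is specified in Section~\ref{sec:first}. Level $j+1$ is defined from level $j$ as follows.

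\paragraph{Nodes} Let $Z=Y_{j+1}^+\cup D\cup(D-Tu)$. A point of $Z$ is \emph{bad} if it lies in $D\cup(D-Tu)$, or shares a row or a column with another point of $Z$. The other points of $Z$ form $\hat X^+$, and $\hat X^-=\hat X^+\cap Y_{j+1}^-$.

\paragraph{Seeds} Let $J\in I_j\setminus\{j+1\}$. A point is \emph{$J$-bad} if it lies in $D$, or lies in $Y_J^+$ and shares a column with another point of $Y_J^+\cup D$. Let $G_J$ consist of the $J$-bad points and all points sharing a column with one of them. Set
\[\hat Y_J^+=Y_J^+\cup G_J,\qquad\hat Y_J^-=\{y\in Y_J^-:\operatorname{dist}(y,D)>10^3\hat R\}.\]
Rarer types are obtained by pairing. With $w=(\hat R,0)$, for each of the $n$ largest $J\in I_j$ we set
\begin{equation}
\label{eq:pair}
\hat Y_{J+n}^\pm=\hat Y_J^\pm\cap(\hat Y_J^\pm-w).
\end{equation}

\paragraph{Defects} We put $z$ in $\hat D$ if the ball of radius $10^4\hat R$ around $z$ contains one of the following:
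\begin{enumerate}[label=(D\arabic*)]
\item two points of $D$ at distance at least $WR/2$;
\item a set of bad points that cannot be covered by $\hat k^{1/2}$ balls of radius $WR$;
\item a square of side $\hat R/\hat k^{6/5}$ disjoint from $Y_{j+1}^-$.
\end{enumerate}

\paragraph{Debris} The set $\hat B$ consists of the bad points, the points of $Y_J^+$ for $J\in I_j\setminus\{j+1\}$, and the points from which a $j$-path in $B$ reaches distance $WR$.

\medskip
We also need three notions at level $j+1$. A point is \emph{calm} if it is within distance $10^3\hat R$ of $\bbZ^2\setminus\hat D$. A point $x$ \emph{hears $y$ in slot $s$} if
\[\xi(x-y),\,\zeta(x-y)\in[10W,T-10W]\quad\text{and}\quad s=\lfloor\xi(x-y)/W\rfloor.\]
There are at most $\hat k^{10}$ slots. Slot $s$ of $x$ is \emph{jammed} if some bad point $y$ satisfies $|x-y|\le10^3\hat R$ and $|\xi(x-y)-sW|\le10W$.

\begin{lem}
\label{lem:calm}
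The following hold at level $j+1$.
\begin{enumerate}
\item A calm point has fewer than $\hat k$ jammed slots.
\item Let $x$ be calm, $z\in x+\hat H$ and $e\in\{\hat u,\hat v\}\cup([1,2]\hat u+[1,2]\hat v)$. Then in $\hat k$ different slots $x$ hears a node $y\in\hat X^-$ with $z-e\in y+\hat H$.
\item Every $z\notin\hat D$ lies in $y+\hat H$ for some $y\in\hat X^-$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the ball of radius $10^4\hat R$ around a point outside $\hat D$. Its bad points are covered by $\hat k^{1/2}$ balls of radius $WR$, each jamming $O(1)$ slots. This gives (1).

Any square of side $\hat R/(2\hat k^{1/10})$ in this ball contains $\hat k^2$ disjoint squares of side $\hat R/\hat k^{6/5}$. All of them meet $Y_{j+1}^-$ and at most $4\hat k^{1/2}$ contain a bad point. So the square contains $\hat k$ points of $\hat X^-$, which gives (3).

For (2), the square $z-e-\hat H$ contains $x-e$, so it contains a square of side $\hat R/(2\hat k^{1/10})$ within distance $\hat R/\hat k^{1/10}$ of $x-e$. Since $\xi(e),\zeta(e)\in[2^{-j-9}T,T/32]$, the point $x$ hears every point of this square. Distinct nodes in it do not share a column, so their slots differ.
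\end{proof}

\subsection{Estimates}
All these sets will be functions of an i.i.d.\ field on $\bbZ^2$, called the \emph{noise}. We assume for $j=0$ that membership of $z$ in a set of level $j$ is a translation-invariant function of the noise within distance $2\cdot10^4R$ of $z$. By induction the same holds at every level. A \emph{block} is a translate of $[0,R)^2$. Put $p_D=\bbP(0\in D)$ and, for a fixed block $Q$,
\[p_J^\pm=R^{-2}\,\bbP(Q\cap Y_J^\pm\neq\varnothing),\qquad p_J^*=R^{-2}\,\bbP\left(\exists y\in Q\cap Y_J^+,\ y'\in Y_J^+:0<|y-y'|\le10^5R\right).\]
Let $\delta=10^{-9}$ and $\delta_j=\delta(1-2^{-1-j/2})$.

\begin{lem}
\label{lem:est}
There is a constant $K$ such that, if the following hold for $j=0$, then they hold for all $j$.
\begin{enumerate}[label=(\alph*)]
\item $p_D\le\lambda_{N+nj}^{4-\delta_j}$.
\item For $J\in I_j$ we have $p_J^-\ge K^{-j}\lambda_J^{1+\delta}$, $p_J^+\le K^j\lambda_J^{1-\delta}$ and $p_J^*\le K^j\lambda_Jk_J^{-100}$.
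\item For the $n$ largest $J\in I_j$ we have $p_J^-\ge\lambda_J^{1+\delta_j}$, $p_J^+\le\lambda_J^{1-\delta_j}$ and $p_J^*\le\lambda_J^{3/2-2\delta_j}$.
\item A given ball of radius $10^5R$ meets $B$ with probability at most $1/k$.
\end{enumerate}
\end{lem}
\begin{proof}
We pass from $j$ to $j+1$. The newest types are so rare that powers of $\hat R$ cost little. Namely, $\delta_{j+1}-\delta_j\ge10^{-10}2^{-j/2}$ and $\log_2(1/\lambda_{N+nj})\ge\ell2^{50+j}$, so
\begin{equation}
\label{eq:slack}
\hat R^{8}\le\lambda_J^{-(\delta_{j+1}-\delta_j)}\qquad\text{for }J\ge N+nj.
\end{equation}

\emph{Old types.} Let $J\in I_j\setminus\{j+1\}$. By (b) and \eqref{eq:scales}, $\hat R^2p_J^+\le k_J^{-1000}$. A ball of radius $O(\hat R)$ contains a defect or two points of $Y_J^+$ with probability $O(\hat R^2e)$, where
\[e=p_D+p_J^*+\hat R^2(p_J^+)^2\le3K^j\lambda_Jk_J^{-100}.\]
Hence $\hat p_J^+\le p_J^++O(e)$ and $\hat p_J^*=O(e)$. A block of level $j+1$ contains $\Theta(\hat R^2/R^2)$ blocks of level $j$ at mutual distance at least $10^5R$. By independence, $\hat p_J^-\ge cp_J^--O(p_D)$ for a constant $c>0$. This gives (b) for these types.

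\emph{New types.} Let $J$ be one of the $n$ largest elements of $I_j$. We claim that
\begin{gather*}
\hat p_{J+n}^-\ge\hat R^{-2}\left((p_J^-)^2-\hat R^3p_D\right),\qquad\hat p_{J+n}^+\le\hat R^7\left((p_J^+)^2+p_D\right),\\
\hat p_{J+n}^*\le\hat R^7\left((p_J^+)^3+(p_J^*)^2+p_D\right).
\end{gather*}
The first bound holds because $\{0\in Y_J^-\}$ and $\{w\in Y_J^-\}$ are independent, each of probability at least $p_J^-$. For the others, suppose that the ball of radius $10^6\hat R$ around $0$ has no defect. Within distance $2\cdot10^5\hat R$ of $0$, each point of $\hat Y_J^+$ is then within $100W$ columns of a point of $Y_J^+$ in the ball. As $\xi(w)\ge T/256$, a point of $\hat Y_{J+n}^+$ requires two distant points of $Y_J^+$. This proves the second bound.

For the third, we may also suppose that the ball does not contain three points of $Y_J^+$ at mutual distance more than $5\cdot10^4R$. Then its points of $Y_J^+$ lie within that distance of two of them, $y_1$ and $y_2$. If $|\xi(y_1-y_2)|<T/500$, no point of $\hat Y_{J+n}^+$ arises. Otherwise, outside an event accounted for by $(p_J^*)^2$, one of the two clusters is a single point, say $y_1$, and this point is not $J$-bad. The rest of $\hat Y_J^+$ occupies $O(W)$ consecutive columns. So only $y_1$ and $y_1-w$ can belong to $\hat Y_{J+n}^+$, and not both. The claim follows. Together with \eqref{eq:slack} it gives (c), and hence (b) for the new types.

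\emph{Defects.} By independence, (D1) occurs in a given ball of radius $2\cdot10^4\hat R$ with probability at most $\hat R^5p_D^2$. By (b),
\[\hat R^2p_{j+1}^-\ge\hat k^{2.9},\qquad\hat R^2p_{j+1}^+\le\hat k^{3.1},\qquad\hat R^2p_{j+1}^*\le\hat k^{-90}.\]
Using independent blocks, (D3) has probability at most $O(\hat R^2)\exp(-c\hat k^{1/2})$.

For (D2), call a \emph{band} the part of this ball in which the column, or the row, lies in $[100iW,100(i+2)W]$, where $i\in\bbZ$. There are $O(\hat k^{10})$ bands, each meeting $O(TW)$ blocks of a fixed tiling. Union bounds give
\begin{equation}
\label{eq:band}
\bbP(\text{a given band contains $m$ points of $Y_{j+1}^+$ at mutual distance $\ge WR$})\le\hat k^{-6m},
\end{equation}
and show that a band contains two points of $Y_{j+1}^+$ with probability at most $\hat k^{-13}$. Call such a band crowded. Parallel bands whose indices differ by at least $3$ are independent. So, except with probability $\exp(-c\hat k^{1/5})$, at most $\hat k^{1/5}$ bands are crowded, and in each band $Y_{j+1}^+$ is covered by $\hat k^{1/5}$ balls of radius $WR$. If (D1) does not occur, the relevant part of $D\cup(D-Tu)$ is covered by two such balls. Every other bad point lies in a crowded band or in one of the $O(1)$ bands meeting these two balls. Thus $O(\hat k^{2/5})$ balls cover the bad points and (D2) does not occur. Altogether $\hat p_D\le\hat R^5p_D^2+\exp(-\hat k^{1/6})$, which gives (a) by \eqref{eq:slack}.

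\emph{Debris.} Fix a ball of radius $10^5\hat R$. A bad point in it requires a nearby defect or crowded band, which has probability $O(\hat k^{-3})$. Seeds of types $J\ge j+2$ contribute $O(\sum_Jk_J^{-1000})$. A $j$-path in $B$ reaching distance $WR$ yields a self-avoiding path of $m=\lfloor W/10^5\rfloor$ squares of side $10^5R$, all meeting $B$, and a quarter of these squares are mutually nonadjacent. By (d) this has probability $O(\hat R^2)(8k^{-1/4})^m$. So (d) holds at level $j+1$.
\end{proof}

\section{Monotone self-simulation}
\label{sec:sim}
In this section $j\ge1$. Each node of level $j$ evaluates a circuit $\Phi$. These circuits jointly simulate a system of particles, which in turn evaluates $\hat\Phi$ for each node of level $j+1$.

\subsection{Circuits}
A \emph{register} of level $j$ is a subset of $\{0,\dots,T-1\}$. Tuples of registers are ordered by inclusion. A \emph{circuit} is an acyclic network with gates $A\cup A'$, $A\cap A'$ and shifts $(A+d)\cap[0,T)$ for $d\in\{0,\pm1,\pm2,\pm4,\dots\}$. We count inputs as gates. Circuits are monotone and have no constants.

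Let $[A]$ be the full register if $A\ne\varnothing$, and the empty one otherwise. With $O(\log T)$ gates we can perform any shift and compute $[A]$. We can therefore test whether $A$ meets $[a,T)$, and turn the full register into $\{0\}$.

The \emph{code} of a binary string has two registers $A_i^0,A_i^1$ for each digit. The one matching the digit is full and the other is empty. For any tuple $A$ of this shape let $\val(A)=\bigcap_i(A_i^0\cup A_i^1)$. A Boolean circuit for a function $f$ gives a circuit $F$ of comparable size with $F(\code(a))=\code(f(a))$: negation exchanges two registers, and $\val(A)$ serves as the constant `true'. We intersect all outputs with $\val(A)$, and say that $F$ \emph{evaluates} $f$. By monotonicity,
\begin{equation}
\label{eq:eval}
A\le\code(a)\ \Rightarrow\ F(A)\le\code(f(a)),\qquad A\ge\code(a)\ \Rightarrow\ F(A)\ge\code(f(a)).
\end{equation}
To \emph{keep} a register under a condition means to intersect it with the register expressing that the condition is true.

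A circuit of level $j+1$ can be \emph{split} into a circuit of level $j$ with $m=\hat T/T$ times as many gates. Replace each register $A$ by the registers $\{s:ms+i\in A\}$ for $0\le i<m$. Since $m$ is a power of two, each allowed shift permutes these registers and applies allowed shifts to them.

\subsection{Particles}
\label{sec:particles}
We first describe the ideal system to be simulated. A \emph{particle} has a colour, a position $z\in\bbZ^2$, an \emph{address} $(s,t)\in\{0,\dots,2T-1\}^2$ and a few registers. Its \emph{origin} is $z-su-tv$. A step along $u$ or $v$ adds $(1,0)$ or $(0,1)$ to the address. The colours are body, signal and $J$-beacon for $J\in I_j\setminus\{j+1\}$.

\paragraph{Bodies} A seed $x$ of type $j+1$ creates a body particle at $x$ with address $(0,0)$, and body particles spread along $u$ and $v$. They carry two \emph{wires} $h,g$ and four \emph{clocks}. Starting a clock means adding the element $0$ to it. With $\gamma=T/W$, the clocks behave as follows.
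\begin{center}
\begin{tabular}{c|l|c|c}
clock&started&passed along&shift per step\\\hline
$a_1$&at the seed&$v$&$\gamma$\\
$a_2$&wherever $a_1\neq\varnothing$&$u$&$1$\\
$b_1$&at the seed&$u$&$1$\\
$b_2$&wherever $b_1$ meets $[T-W,T)$&$v$&$\gamma$
\end{tabular}
\end{center}
A particle with $a_2=\varnothing$ is erased. The \emph{body of $x$} thus consists of particles at $x+su+tv$ for $0\le s<T$ and $0\le t<W$. A body particle \emph{fires} if $a_2$ meets $[T-W,T)$, $b_2$ meets $[T-\gamma,T)$ and $g\neq\varnothing$. In the body of $x$ only the last $W$ particles of the top row can fire. We time two routes to this corner so that a single defect cannot cause firing along a whole row.

\paragraph{Rays} Signals and beacons are called \emph{rays}. They move along $v$, carrying a wire $g$ and a clock which is shifted by $1$ at each step. They are erased when the clock is empty. A body particle firing at $z$ starts a signal at $z+v$, with the same origin and the same $g$. A seed of type $J>j+1$ starts a $J$-beacon with address $(0,0)$ and $g$ full.

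\paragraph{Computation in a body} A body evaluates a circuit $\Gamma$ with fewer than $W$ gates, numbered from $0$ in topological order. Gate $i$ is assigned row $i$ and column $T-W+i$. The wire $h$ runs along $u$ and the wire $g$ along $v$. Both start empty and are copied, with the following exceptions.
\begin{itemize}
\item In row $i$, at the column of the earlier argument of gate $i$, the wire $h$ is replaced by $g$, shifted if the gate is a shift. At the column of the other argument it is replaced by $h\cup g$ or $h\cap g$.
\item In row $i$, at the column of gate $i$, the wire $g$ is replaced by $h$.
\item In the top row, $g$ is emptied unless the column belongs to an output of $\Gamma$.
\end{itemize}
Each address thus prescribes one of $O(\log T)$ instructions. In addition, each input $i$ of $\Gamma$ has a \emph{port}. This consists of a ray colour, an interval of columns in $[0,T-W)$, and a condition on the address of the ray and on its origin relative to $x$. A particle at $z$, in row $i$ and in one of these columns, adds to $h$ the wire of each ray particle of that colour in $z-[1,2]u-[1,2]v$ satisfying the condition. We specify $\Gamma$ below.

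\subsection{The circuit of a node}
The \emph{cells} of a node $x$ are the squares $y+[0,\mu)^2$ with $y\in x+\mu\bbZ^2$. The \emph{record} of a particle in a cell consists of the code of its position within the cell, the code of its address, and its registers. We also call any tuple of registers of this shape a record. A \emph{state} of $x$ has one record for each colour and each cell in $x+H$. The \emph{digest} of a set $Y$ in a cell $Q$ is the union of the codes of the positions of the points of $Y\cap Q$. The \emph{message} to $x$ from a node $y$ in state $\theta$ is $(\code(y-x),\theta)$ if $\theta$ is nonempty, and is empty otherwise.

The input of $\Phi$ has room for one message in each slot, and for one digest for each $J\in I_j$ and each cell in $x+H$. Its output is a state, computed in two steps.

\paragraph{Gathering} Fix a colour and a cell $Q$ of $x$ within distance $10R$ of $x+H$. Each record of this colour in a slot refers to a cell $Q'$ of the sender $y$. We evaluate two conditions separately. The first is that $Q'$ meets $Q$, and uses only the code of $y-x$. The second is that the particle lies in $Q$, and uses this code and the position. We keep the record under both conditions, with its position re-evaluated relative to $Q$, and take the union over $Q'$. In each register, the \emph{gathered record} of $Q$ contains the elements obtained in at least $k$ slots. This threshold takes $O(k^{11})$ gates per register.

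\paragraph{Updating} For a cell $Q\subset x+H$ we apply the rules of Section~\ref{sec:particles} to the digests in $Q$ and to the gathered records of $Q-u$, $Q-v$ and the cells meeting $Q-[1,2]u-[1,2]v$, as follows.
\begin{itemize}
\item Contributions to the same register are united. Positions are copied from the predecessors, since $u,v\in\mu\bbZ^2$, and the increments of their addresses are evaluated.
\item A digest $A$ contributes the position $A$. The address, clocks and wires that it starts are produced from $\val(A)$.
\item Conditions on clocks and wires use the tests above. The whole contribution of a body record to a signal is kept under the condition that it fires.
\item The result of each instruction is kept under the condition that the new address prescribes it.
\item The wire of a ray record is read under two conditions, evaluated separately. The first is that the new address belongs to a port of that colour. The second is the condition of that port, which uses both positions and both addresses.
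\item Finally, a body record is intersected with $[a_2]$, and a ray record with $[c]$, where $c$ is its clock.
\end{itemize}

\paragraph{The circuit $\Gamma$} This is the split form of $\hat\Phi$, with its inputs supplied as follows. Here $x$ is the origin of the body.
\begin{enumerate}[label=(P\arabic*)]
\item The ports of slot $s$ use the columns $[T-(s+2)W,\,T-sW+2]$ and read signals whose origin $y$ is heard by $x$ in slot $s$. For a register of the state they read the signal fired from the corresponding output column. For a register of $\code(y-x)$ they read all signals for which that register should be full, and then $[\,\cdot\,]$ is applied.
\item Let $J\in I_j\setminus\{j+1\}$, and let $Q$ be a cell of level $j+1$ in $x+\hat H$ or $x+\hat H+w$. The ports of its digest use the columns within $W$ of those of $Q-x$ and read $J$-beacons with origin in $Q$. Each register reads the beacons for which it is full in the code of the origin.
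\item The digest in $Q$ of a new type $J+n$ is $A\cap A'$ with each register intersected with $\val(A\cap A')$, where $A$ and $A'$ are the digests of type $J$ read for $Q$ and $Q+w$.
\end{enumerate}
The ports are in the right place. If $x$ hears $y$ in slot $s$, every signal of $y$ crosses every row of the body of $x$ and is read in a column given in (P1). The points of $\hat H\cup(\hat H+w)$ have column in $[T/6,T/2]$ and row in $[-T/2,-T/6]$, so the same holds for the beacons in (P2).

This description of $\Phi$ refers to $\hat\Phi$, and requires $\Gamma$ to have fewer than $W$ gates. The next lemma resolves both points.
\begin{lem}
There exist circuits $(\Phi_j)_{j\ge1}$ as described, with $\Phi_j$ having at most $k_j^{70}$ gates. In particular, $\Gamma$ has at most $k^{80}<W$ gates.
\end{lem}
\begin{proof}
The functions evaluated in $\Phi_j$ are the changes of cell, the address increments, and the instructions and ports of $\Gamma$. Their names and arguments have $O(\ell_j)$ digits. Given a Turing machine $\mathsf M$, define $\Phi_j^{\mathsf M}$ by performing each evaluation with the standard tableau circuit \cite[Theorem 9.30]{Sip} for $k_j$ steps of $\mathsf M$. The input of $\mathsf M$ consists of $\ell$, $j$, the name of the function and the argument. This definition is not circular.

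Each tableau has $O_{\mathsf M}(k^2)$ gates. There are at most $k^{10}$ slots and $O(k^{24})$ cells, while the numbers of colours and of registers in a record are polynomial in $\ell_j$. The largest part of the circuit ranges over a slot and two cells. So $\Phi_j^{\mathsf M}$ has at most $k^{70}$ gates once $\ell$ is large in terms of $\mathsf M$.

The circuit is described by a bounded number of nested loops, and a tableau repeats one fixed subcircuit. After padding, we can therefore number the gates in topological order so that the type and arguments of a gate are computable from $\mathsf M$, $\ell$, $j$ and its number in time polynomial in $|\mathsf M|+\ell_j$. The same holds for the circuit $\Gamma$ built from $\Phi_{j+1}^{\mathsf M}$ and for its ports. Hence one algorithm, given a description of $\mathsf M$, computes the correct value of each of our functions in polynomial time. It inspects the wiring of the tableaux, but never runs $\mathsf M$.

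By Kleene's recursion theorem and its usual proof \cite[Theorem 6.3]{Sip}, there is a machine $\mathsf M$ which first writes down its own description and then runs this algorithm. Its running time is polynomial in $\ell_j$, so it is less than $k_j$ for all $j$ when $\ell$ is large. Take $\Phi_j=\Phi_j^{\mathsf M}$.
\end{proof}

\subsection{From one level to the next}
Suppose that states $\theta^+(x)$ for $x\in X^+$ and $\theta^-(x)$ for $x\in X^-$ are given. Define inputs $\In^\pm(x)$ of $\Phi$ as follows. The digests are those of the sets $Y_J^\pm$. Slot $s$ contains the message of the node $y\in X^\pm$ heard in that slot, in state $\theta^\pm(y)$. There is at most one such node, and if there is none the slot is empty. Finally, in $\In^+(x)$ all registers of jammed slots are made full.

\begin{defn}
The pair $(\theta^-,\theta^+)$ is a \emph{run of level $j$} if $\theta^-\le\theta^+$ on $X^-$ and
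\[\theta^+(x)\le\Phi(\In^+(x))\ \text{ for calm }x\in X^+,\qquad\theta^-(x)\ge\Phi(\In^-(x))\ \text{ for calm }x\in X^-.\]
\end{defn}

Fix a run. The \emph{upper records} of $x\in X^+$ are those of $\Phi(\In^+(x))$ if $x$ is calm, and those of $\theta^+(x)$ otherwise. An upper record whose cell avoids $D$ belongs to a calm node. A record is \emph{bounded} by a set of particles if it is empty, or is at most the record of one of these particles lying in its cell. A particle at $z$ is \emph{held} if, for all $x\in X^-$ with $z\in x+H$, the corresponding record of $\theta^-(x)$ is at least the record of the particle.

By Lemma~\ref{lem:calm}(1), every element gathered by a calm node from $\In^+$ is obtained in some slot which is not jammed. Together with \eqref{eq:eval}, this gives the first two properties below. The third follows from Lemma~\ref{lem:calm}(2) and \eqref{eq:eval}.
\begin{enumerate}[label=(G\arabic*)]
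\item Every element of a clock or wire gathered for $Q$ from $\In^+$ by a calm node belongs to the same register of an upper record whose cell meets $Q$.
\item If the upper records of one colour in cells meeting $Q$ are bounded by a set of particles at mutual distance at least $R$, so is the record gathered for $Q$ from $\In^+$ by a calm node.
\item If $z\notin D$, a particle produced at $z$ by the rules of Section~\ref{sec:particles} from held particles and sure seeds is held.
\end{enumerate}

Near a defect the addresses may be meaningless, but the clocks still confine the records to thin sets. Let
\[P_y=y+[-W,T+W]u+[-W,2W]v,\qquad V_y=y+[-2W,W]u+[-W,T+2W]v.\]
\begin{lem}
\label{lem:confine}
Let $Q$ be the cell of a nonempty upper record.
\begin{enumerate}
\item For a body record, $Q\subset P_y$ for some $y\in Z$.
\item For a $J$-beacon record, $Q\subset V_y$ for some $y\in Y_J^+\cup D$.
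\item For a signal record, assume that (D1) does not occur within distance $10^3\hat R$ of $Q$. Then $Q\subset V_{y+Tu}$ for some $y\in Z$. If moreover $Q$ avoids $D$ and the body record gathered for $Q-v$ fires, then $Q\subset P_y\cap V_{y+Tu}$ for some $y\in Z$.
\end{enumerate}
\end{lem}
\begin{proof}
If $Q$ meets $D$ the claims are immediate. Otherwise the clock $a_2$, or the clock of the ray, is nonempty. By (G1) we can trace an element of a clock backwards, undoing one shift at each step, until the clock is started or the cell meets $D$. When a clock is started by another clock, we continue with that one. Such a trace has at most $3T$ steps, each within $\mu$ of $-u$ or $-v$. The total error is $O(T\mu)$, which is less than $WR/10$ by \eqref{eq:scales}. This proves (1) and (2).

A signal is traced to a defect or to a firing record, so it remains to locate the latter. Trace back an element of $a_2\cap[T-W,T)$ and an element of $b_2\cap[T-\gamma,T)$. Up to the error above, the firing record lies in $y+[T-W,T]u+[0,W]v$ in each of the following cases:
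\begin{itemize}
\item $a_2$ is traced to its start, and then $a_1$ to a seed or defect $y$;
\item $b_2$ is traced to a defect $y+Tu$;
\item $b_2$ is traced to its start, and then $b_1$ to a seed $y$.
\end{itemize}
In all three cases $y\in Z$. In the only remaining case, $a_2$ leads to a defect in the row of the firing record, while $b_2$ and $b_1$ lead to a defect $W-1$ rows lower. This is an instance of (D1).
\end{proof}

\begin{prop}
\label{prop:step}
A run of level $j$ induces a run $(\hat\theta^-,\hat\theta^+)$ of level $j+1$ with the following properties.
\begin{enumerate}
\item The state $\hat\theta^+(y)$ is a function of the upper records within distance $10^3\hat R$ of $y$.
\item If $y\in\hat X^+$, the state $\hat\theta^+(y)$ is empty and (D1) does not occur within distance $2\cdot10^3\hat R$ of $y$, then all upper signal records in $V_{y+Tu}$ are empty.
\end{enumerate}
\end{prop}
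\begin{proof}
\emph{Definition of $\hat\theta^+$.} Let $y\in\hat X^+$. Since $y$ is not bad, $P_y$ is at distance more than $90WR$ from $D$ and from $P_{y'}$ for every other $y'\in Z$. We claim that the upper body records in $P_y$ are bounded by the body of $y$ with all wires full. We use induction on the time coordinate of the cell $Q\subset P_y$. By Lemma~\ref{lem:confine}(1), nonempty upper body records in cells meeting $Q-u$ or $Q-v$ lie in $P_y$. By induction and (G2), the gathered records are then bounded by the body of $y$. The only possible seed of type $j+1$ in $Q$ is $y$. So all contributions to the position, address and clocks in $Q$ are at most those of one particle with origin $y$. If its address is outside $[0,T)\times[0,W)$, the clock $a_2$ is empty and the record is erased. This proves the claim.

For each output column of the body of $y$, take the union of the wires $g$ over the upper body records whose cell contains the top particle of that column. These registers are the split form of a state, which we call $\hat\theta^+(y)$. Then (1) holds.

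The same induction applies to rays. If $y\in Y_J^+$ is not $J$-bad, the upper $J$-beacon records in $V_y$ are bounded by the beacon of $y$. Now let $y\in\hat X^+$, with no instance of (D1) within distance $2\cdot10^3\hat R$. The set $V_{y+Tu}$ is far from $D$ and from $V_{y'+Tu}$ for every other $y'\in Z$. By Lemma~\ref{lem:confine}(3), signals in it are started only inside $P_y$. Its upper signal records are therefore bounded by the signals that the body of $y$ fires when its output is $\hat\theta^+(y)$. In particular (2) holds.

\emph{The upper inequality.} Let $x\in\hat X^+$ be calm. By the claim and \eqref{eq:eval}, only the instruction and the port prescribed by the true address contribute to an upper body record in $P_x$. By (G1) and monotonicity, it is enough to show that (P1)--(P3) supply at most the input $\In^+(x)$ of level $j+1$.

A signal record read by a port of slot $s$ lies in $V_{y+Tu}$ for some $y\in Z$ with $|x-y|\le10^3\hat R$ and $|\xi(x-y)-sW|\le10W$. If $y$ is bad, the slot is jammed and there is nothing to prove. Otherwise the record is bounded by the signals of $y$. It then contributes only if $x$ hears $y$ in slot $s$, and contributes at most the message of $y$.

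A beacon record read by a port of type $J$ and cell $Q$ lies in $V_y$, where $y\in Y_J^+\cup D$ shares a column with every other point of $Q$. If $y$ is $J$-bad, then $Q\subset G_J$. We also have $Q\subset G_J$ if $Q$ contains two points of $Y_J^+$. So either $Q\subset\hat Y_J^+$, or the digest read is empty, or it is at most the code of a single point of $Q\cap Y_J^+$. In each case it is at most the digest of $\hat Y_J^+$.

The same alternatives handle (P3). If one of $Q$ and $Q+w$ lies in $\hat Y_J^+$, the result is at most the digest of $\hat Y_{J+n}^+$ by \eqref{eq:pair}. If each gives at most the code of a single point, then either these points differ by $w$, or $\val(A\cap A')$ is empty. The required bound holds in both cases.

\emph{The lower inequality.} Let $y\in\hat X^-$. It is a sure seed and its body avoids $D$, so by (G3) its body is held with empty wires. A particle held with two values of a wire is held with their union. Define $\hat\theta^-(y)$ by the largest values of $g$ with which the top particles of the output columns are held. By Lemma~\ref{lem:calm}(3) and $\theta^-\le\theta^+$, we have $\hat\theta^-(y)\le\hat\theta^+(y)$.

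As $V_{y+Tu}$ avoids $D$, the signals carrying $\hat\theta^-(y)$ are held. So are the beacons of the points of $\hat Y_J^-$ for $J\in I_j\setminus\{j+1\}$. Hence for $x\in\hat X^-$, (P1)--(P3) supply at least the input $\In^-(x)$ of level $j+1$ from held particles. Applying (G3) along the body of $x$ gives $\hat\theta^-(x)\ge\hat\Phi(\In^-(x))$.
\end{proof}

\subsection{Finite clusters and long memory}
Assume from now on that (a)--(d) of Lemma~\ref{lem:est} hold. A run of level $1$ induces runs of all levels. Set
\[A_j=B_j\cup\{x\in X_j^+:\theta_j^+(x)\text{ is nonempty}\}.\]
\begin{prop}
\label{prop:finite}
Almost surely, there is no run of level $1$ for which $A_1$ contains an unbounded $1$-path.
\end{prop}
\begin{proof}
Let $z\in A_j$ be at distance more than $10^4\hat R$ from $A_{j+1}$. Recall that $\hat B$ contains $D$, the bad points and the seeds of types $J>j+1$. By Lemma~\ref{lem:confine} and Proposition~\ref{prop:step}(2), every nonempty upper record within distance $2\cdot10^3\hat R$ of $z$ is a body record in some $P_y$ with $y\in\hat X^+$. Thus each point of $A_j$ within distance $10^3\hat R$ of $z$ lies in $B$ or within distance $50R$ of such a set $P_y$. These sets are more than $90WR$ apart, and no $j$-path in $B$ starting in this region reaches distance $WR$. A $j$-path in $A_j$ from $z$ therefore visits the neighbourhood of at most one $P_y$, and stays within distance $200\hat R$ of $z$.

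So every point of an unbounded $j$-path in $A_j$ is within distance $10^4\hat R$ of $A_{j+1}$, and we obtain an unbounded $(j+1)$-path in $A_{j+1}$. If an unbounded $1$-path in $A_1$ starts at a given point $z$, it follows that $A_j$ comes within distance $10^5R_j$ of $z$ for every $j$. By Lemma~\ref{lem:confine}, this requires one of three events: $B$ comes within distance $10^5R$ of $z$; $\hat B$ comes within distance $10^5\hat R$ of $z$; or $P_y\cup V_{y+Tu}$ comes within distance $O(R)$ of $z$ for some $y\in Y_{j+1}^+$. These events do not depend on the run. Their probabilities tend to $0$ by Lemma~\ref{lem:est}(d) and \eqref{eq:band}.
\end{proof}

\begin{prop}
\label{prop:memory}
Let $\sigma\subset\bbZ^2$ be a random set. Consider a run of level $1$ in which $\theta^+(x)$ is a function of $\sigma$ within distance $R_1$ of $x$. Suppose that for some $\rho$ and all $z,t$ there is a function of the noise within distance $\rho t$ of $z$ which differs from $\mathbf 1_{z\in\sigma}$ with probability at most $\alpha_t$. Then $\alpha_{R_j}\ge R_j^{-10.5}$ for all large $j$.
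\end{prop}
\begin{proof}
Take $J=j+2n\in I_j$. Since $\lambda_J=\lambda_j^4$, both $p_J^\pm$ lie between $R^{-8.01}$ and $R^{-7.99}$. Let $E(z)$ be the event that some upper $J$-beacon record of level $j$ in a cell containing $z$ is nonempty. By Lemma~\ref{lem:confine}(2),
\[\bbP(E(z))\le O(\hat R^2)(p_J^++p_D)\le R^{-5.9}.\]
If $0\in\hat Y_J^-$, the beacon of $0$ is held. By Lemma~\ref{lem:calm}(3),
\[\bbP\big(E(0)\cap E((T-1)v)\big)\ge p_J^--O(\hat R^2)p_D\ge R^{-8.1}.\]
By Proposition~\ref{prop:step}(1), $E(z)$ is determined by $\sigma$ and the noise within distance $O(R)$ of $z$. Replace $\sigma$ by its approximation with $t=R$. Each of the two events changes with probability at most $\beta=O(R^2)\alpha_R$, and for large $j$ they become independent. So $R^{-8.1}\le(R^{-5.9}+\beta)^2+2\beta$, which gives the result.
\end{proof}

\section{Cellular automata and bootstrap percolation}
\label{sec:base}
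\subsection{The first level}
\label{sec:first}
Let $M=2^{60}$ and $\varepsilon=R_0^{-M}$. We treat two kinds of i.i.d.\ noise together.
\begin{itemize}
\item In the \emph{PCA case} a site is dead, marked, plain or faulty. The first two probabilities are within $\varepsilon$ of $1/4$ and the last is at most $\varepsilon$. We set $\pi=1/4$.
\item In the \emph{BP case} a site is dead with probability $q$, where $|q-1/4|\le\varepsilon$, and marked otherwise. We set $\pi=3/4$.
\end{itemize}
For $1\le J\le N$ let $s_J=\lceil\log\lambda_J/\log\pi\rceil=O(\ell)$ and $S_J=\{(i,i^2):1\le i\le s_J\}$. A translate $y+S_J$ is an \emph{arc} based at $y$. Arcs with different bases have at most one common site, and an arc has at most one site at any given time. A site is \emph{spontaneous} if it is marked, in the PCA case, or lies on an entirely marked arc, in the BP case.

The \emph{tape} of $x$ is a segment of consecutive sites with equal time coordinate, starting at $x+(0,2s_N^2+1)$. It has one group of $k_0$ consecutive sites for each bit of a state of level $1$. Its length is at most $k_1^{70}T_1k_0\le\Delta:=R_0^{1/100}$.

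Given $\sigma\subset\bbZ^2$, let $Y_J(\sigma)=\{y:y+S_J\subset\sigma\}$ for $J\le N$. For $N<J\le N+n$ let $Y_J(\sigma)=Y_{J-n}(\sigma)\cap(Y_{J-n}(\sigma)-(R_1,0))$. The state $\theta_\sigma(x)$ is empty if $x\notin Y_1(\sigma)$. Otherwise a bit of $\theta_\sigma(x)$ is $1$ when $\sigma$ contains at least half of its group on the tape of $x$. Let $\In_\sigma(x)$ be the input of $\Phi_1$ with the digests of the sets $Y_J(\sigma)$, in which each slot contains the union of the messages of all points $y$ heard in it, in the states $\theta_\sigma(y)$.

Define $\phi(\sigma)$ as the union, over $x\in Y_1(\sigma)$, of the groups on the tape of $x$ whose bit is $1$ in $\Phi_1(\In_\sigma(x))$. The map $\phi$ is increasing and translation invariant, with $\phi(\varnothing)=\varnothing$ and $\phi(\bbZ^2)=\bbZ^2$. With $r=10^3R_1$, whether $z\in\phi(\sigma)$ depends only on the restriction of $\sigma$ to
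\begin{equation}
\label{eq:range}
z+[-r,r]\times[-r,-s_N^2-1].
\end{equation}
Call $\sigma$ a \emph{solution} if, for every site $z$ that is not faulty,
\begin{equation}
\label{eq:solution}
z\in\sigma\iff z\text{ is not dead, and $z$ is spontaneous or belongs to }\phi(\sigma).
\end{equation}

We now define the environment of level $0$. A point $y$ is a \emph{candidate} if $y+S_1$ has no dead site. Put $z$ in $D_0$ if the ball of radius $10R_0$ around $z$ contains one of the following:
\begin{itemize}
\item a faulty site;
\item $M$ candidates in a ball of radius $3\Delta$;
\item $k_0$ consecutive sites with equal time coordinate, of which at least a third are dead or, in the PCA case, at least a third are marked.
\end{itemize}
At level $0$, let $Y_J^-$ be the set of $y$ for which $y+S_J$ is entirely marked. Let $Y_J^+$ consist of $D_0$ and all $y$ for which $y+S_J$ has at most $M$ unmarked sites.

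\begin{lem}
\label{lem:base}
This environment satisfies the hypotheses of Lemma~\ref{lem:est}. For every solution $\sigma$, the states $\theta^\pm=\theta_\sigma$ form a run of level $1$. Moreover, every faulty site and every site of $\phi(\sigma)$ is within distance $R_0$ of $A_1$.
\end{lem}
\begin{proof}
A point is a candidate with probability at most $\lambda_1^{1/5}\le R_0^{-0.39}$. So $M$ given points are all candidates with probability at most $2^{M^2}R_0^{-0.39M}$. By union and Chernoff bounds,
\[p_D\le O(R_0^2)\left(\varepsilon+R_0^{-M/3}+e^{-ck_0}\right)\le\lambda_N^4.\]
A given point lies in $Y_J^-$ with probability $\Theta(\lambda_J)$, and in $Y_J^+\setminus D_0$ with probability at most $\ell^{O(1)}\lambda_J$. Two given points both lie in $Y_J^-\cup(Y_J^+\setminus D_0)$ with probability at most $\ell^{O(1)}\lambda_J^2$. Thus $p_J^+\le\ell^{O(1)}\lambda_J$ and $p_J^*\le\ell^{O(1)}R_0^2\lambda_J^2$. As $R_0^2\lambda_J\le k_J^{-1000}$, inclusion--exclusion gives $p_J^-\ge c\lambda_J$. These bounds imply (a)--(c), and (d) is trivial.

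Let $\sigma$ be a solution. We claim that $Y_J^-\subset Y_J(\sigma)\subset Y_J^+$ at level $0$. Only the second inclusion in the PCA case needs proof. If $y\in Y_J(\sigma)\setminus D_0$, each unmarked site of $y+S_J$ lies in $\phi(\sigma)$, hence on the tape of a candidate within distance $3\Delta$ of $y$. There are fewer than $M$ such tapes and each meets the arc at most once, which proves the claim. The same inclusions follow for the seeds of level $1$. Every point of $Y_1(\sigma)$ heard by $x$ is a node or jams its slot. Consequently
\[\In^-(x)\le\In_\sigma(x)\le\In^+(x).\]

Let $x\in X_1^+\cap Y_1(\sigma)$. No other point of $Y_1(\sigma)$ is within distance $R_0$ of $x$. So a site on its tape lies in $\phi(\sigma)$ exactly when its bit is $1$ in $\Phi_1(\In_\sigma(x))$. Since $x\notin D_0$, no site of the tape is faulty, and in each group less than a third of the sites are dead and less than a third are spontaneous. In the BP case the last fact holds because each nearby candidate accounts for at most one spontaneous site on the tape. By \eqref{eq:solution}, $\theta_\sigma(x)=\Phi_1(\In_\sigma(x))$. The other points of $X_1^+$ have empty state and are not in $X_1^-$. Hence we have a run.

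Finally, faulty sites belong to $D_0\subset B_1$. A site of $\phi(\sigma)$ is on the tape of some $x\in Y_1(\sigma)$ with $\Phi_1(\In_\sigma(x))$ nonempty. Either $x$ is bad, or it is a node with nonempty state. In both cases $x\in A_1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:PCA}}
Take $\phi$ from the PCA case, let $\cU=\{\sigma\subset\Lambda:0\in\phi(\sigma)\}$, and let $\upsilon$ be any attractive PCA of range $r$ at total variation distance less than $\varepsilon$ from
\[\tfrac14\delta_\varnothing+\tfrac14\delta_{2^\Lambda}+\tfrac12\delta_{\cU}.\]
Declare $z$ dead, marked or plain when $\cU_z$ is $\varnothing$, $2^\Lambda$ or $\cU$ respectively, and faulty otherwise. Start the PCA from all ones and from all zeros at a time tending to $-\infty$. The monotone limits $\sigma\supset\sigma'$ are solutions, and $m_t\to\bbP_\upsilon(0\in\sigma\setminus\sigma')$.

If $z\in\sigma\setminus\sigma'$, then $z$ is faulty or lies in $\phi(\sigma)$, and $z+\Lambda$ contains another site of $\sigma\setminus\sigma'$. Iterating and using Lemma~\ref{lem:base}, we get an unbounded $1$-path in $A_1$. By Proposition~\ref{prop:finite} this has probability zero, so $\upsilon$ is ergodic.

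Starting from all ones $t$ steps before $z$ approximates $\mathbf 1_{z\in\sigma}$ with error probability at most $m_t$. Proposition~\ref{prop:memory} gives $m_{R_j}\ge R_j^{-10.5}$ for large $j$. For $R_{j-1}\le t\le R_j$ we conclude that $m_t\ge m_{R_j}\ge t^{-11}$.\qed

\subsection{Proof of Theorem \ref{th:BP}}
Take $\phi$ from the BP case, the dead sites being the initially infected ones. Write $z\prec z'$ if $z'-z\in[-2r,2r]\times[1,2r]$. A site is \emph{active} for a set $C$ if it lies in $C\cap\phi(C)$. When the current healthy set is $C$, we let $z\in C$ stay healthy exactly when one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The site $z$ is active, and $z\prec z'$ for some active site $z'$.
\item The site $z$ lies on an arc contained in $C$, and there is an active site $z'$ with $y\prec z'$ for all sites $y$ of this arc.
\end{enumerate}
This condition is increasing in $C$, translation invariant and of finite range $\rho$. So it defines a BP, whose update family consists of the minimal subsets of $\bbZ^2\setminus\{0\}$ whose infection makes it fail at $0$.

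The right-hand side of \eqref{eq:solution} defines an increasing map of $\sigma$. Iterating it from $\bbZ^2$ gives the largest solution $\sigma$, which contains every set that is contained in its own image.

\emph{Every site becomes infected.} Let $C$ be the set of sites that stay healthy forever. Each of them satisfies (i) or (ii) for $C$, so it is spontaneous or lies in $\phi(C)$. Hence $C\subset\sigma$. Also, each $z\in C$ has an active $z'\in C$ with $z\prec z'$. If $C\neq\varnothing$, we obtain an infinite chain $z_1\prec z_2\prec\cdots$ in $\phi(C)\subset\phi(\sigma)$. By Lemma~\ref{lem:base} and Proposition~\ref{prop:finite}, this has probability zero.

\emph{Infection is slow.} Let $z$ be active for $\sigma$. Let $L$ be the set of first terms of chains $z_1\prec\dots\prec z_i=z$, with $i\ge1$, of sites active for $\sigma$. Let $C$ be the union of $L$ and of all entirely marked arcs whose sites all precede some single site of $L$.

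Fix $z'\in L$. A site of $\sigma$ in the neighbourhood \eqref{eq:range} of $z'$ is either active, and then it is in $L$, or it lies on a marked arc all of whose sites precede $z'$. So $C$ and $\sigma$ agree on this neighbourhood, and $z'$ is active for $C$. It follows that every site of $C\setminus\{z\}$ satisfies (i) or (ii) for $C$. By induction on $t$, the sites of $C$ at distance more than $\rho t$ from $z$ are healthy at time $t$.

Now approximate $\mathbf 1_{z\in\sigma}$, for an arbitrary $z$, by solving \eqref{eq:solution} forward from the empty configuration on all sites at least $t$ time units before $z$. Within the computed region, a site where the result differs from $\sigma$ is active for $\sigma$, and has another disagreement in its neighbourhood \eqref{eq:range}. An error at $z$ therefore produces a site of $L$ whose distance from $z$ is between $t-r$ and $rt$. For large $t$ the error probability is thus at most
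\[\alpha_t=(2rt+1)^2\,\bbP_q\big(\tau_0>t/(2\rho)\big).\]
Proposition~\ref{prop:memory} gives $\bbP_q(\tau_0>R_j/(2\rho))\ge R_j^{-13}$ for large $j$. Since $R_{j+1}\le R_j^{1.001}$, we get $\bbP_q(\tau_0>t)\ge t^{-14}$ for all large $t$.\qed

\section{Further directions}
Our examples have an enormous range. They say nothing about Schonmann's question \cite{Sch} on sharpness for nearest-neighbour update families. Nor do they address the question of \cite{H22} on convergence in the cooperative survival phase.

The automata of Theorem~\ref{th:PCA} use memory, and the simulation relies on exact space-time positions. So we answer the question of \cite{BDM} only in the discrete-time setting of \cite{H22}.
\begin{ques}
Is there an open set of ergodic but not exponentially ergodic systems among attractive PCA without memory, or among finite-range attractive spin systems in continuous time?
\end{ques}

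\end{document}
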